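\documentclass[10pt,a4paper,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage[a4paper, hmarginratio=1:1]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumitem, hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\Zz{\mathbb{Z}}
\newcommand\Qq{\mathbb{Q}}
\newcommand\Rr{\mathbb{R}}
\newcommand\Mod{\mathrm{Mod}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\BNS{\mathrm{BNS}}
\newcommand\HH{\mathrm{H}}
\newcommand\I{\mathcal{I}}
\newcommand\J{\mathcal{J}}
\newcommand\K{\mathcal{K}}
\newcommand\U{\mathcal{U}}

\begin{document}

\title[Finite generation of Torelli groups and Johnson filtrations]{Finite generation of Torelli groups and Johnson filtrations of surfaces with any number of boundary components}
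\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly which subsurface Torelli groups are finitely generated. In genus at least 3 all of them are, for any number of boundary components and any embedding. In the same range we show that every term of the lower central series and of the Johnson filtration is finitely generated. In particular, the Johnson kernel of the closed surface of genus 3 is finitely generated, and the stable range in the theorem of Church, Ershov and Putman can be removed.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact oriented surface with at most one boundary component. Its \emph{Torelli group} $\I(\Sigma)$ consists of the elements of the mapping class group $\Mod(\Sigma)$ that act trivially on $\HH_1(\Sigma;\Zz)$. For a connected subsurface $S\subset\Sigma$, extension by the identity gives a homomorphism $\lambda_*:\Mod(S)\to\Mod(\Sigma)$. Following Putman \cite{P1} we set $\I(\Sigma,S)=\lambda_*^{-1}(\I(\Sigma))$. This group depends only on how the components of $\partial S$ are distributed among the components of $\Sigma\setminus S$.

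Johnson proved that $\I(\Sigma)$ is finitely generated in genus at least 3 \cite{J2}. Putman's Birman exact sequence \cite[Theorem 1.2]{P1} extends this to $\I(\Sigma,S)$ when every component of $\partial S$ separates $\Sigma$. A nonseparating boundary component is harder to treat, because the kernel of that sequence is then an infinitely generated free group. The first such case was settled recently.

\begin{theorem}[Stylianakis {\cite[Theorem A]{St}}]
Suppose that $S\subset \Sigma$ has genus at least 3, exactly two boundary components, and connected complement. Then $\I(\Sigma,S)$ is finitely generated.
\end{theorem}

Stylianakis suggests that the number of boundary components should not matter. Our first theorem confirms this and decides all the remaining cases.

\begin{maintheorem}\label{thmA}
Let $S\subset\Sigma$ have genus $g$, and let $r$ be the number of components of $\partial S$ that are nonseparating in $\Sigma$. Then $\I(\Sigma,S)$ is finitely generated if and only if one of the following holds:
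\[ g\geq 3; \qquad\quad g=1 \text{ and } r=0; \qquad\quad g=0 \text{ and } r\leq 3. \]
\end{maintheorem}

\subsection*{Johnson kernel and Johnson filtration}
Write $\gamma_kG$ for the lower central series of a group $G$. The $k$-th term $\J_k(\Sigma)$ of the \emph{Johnson filtration} is the kernel of the action of $\Mod(\Sigma)$ on $\pi_1(\Sigma)/\gamma_{k+1}\pi_1(\Sigma)$, where the action is an outer one if $\Sigma$ is closed. It contains $\gamma_k\I(\Sigma)$. We have $\J_1(\Sigma)=\I(\Sigma)$, and $\K(\Sigma)=\J_2(\Sigma)$ is the \emph{Johnson kernel}. Let $\J_k(\Sigma,S)$ and $\K(\Sigma,S)$ be the preimages of these groups under $\lambda_*$.

Ershov--He \cite{EH} showed that $\K(\Sigma)$ is finitely generated in genus $g\geq12$. Church--Ershov--Putman \cite{CEP} lowered the bound to $g\geq4$. For $k\geq 3$ they proved that $\gamma_k\I(\Sigma)$ and $\J_k(\Sigma)$ are finitely generated when $g\geq 2k-1$. Stylianakis \cite[Theorem C]{St} treated $\K(\Sigma,S)$ when $S$ has genus at least 4, two boundary components and connected complement. In genus 3, Gaifullin \cite{Ga} proved that the abelianization of $\K(\Sigma)$ is finitely generated, and Pshenichnyi \cite{Ps} proved the same for $[\I(\Sigma),\I(\Sigma)]$. These works leave open the finite generation of the genus 3 Johnson kernel itself, and that of the deep terms of the filtration in any fixed genus. We answer both questions.

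\begin{maintheorem}\label{thmB}
Let $S\subset\Sigma$ have genus at least 3 and any number of boundary components, possibly zero. For every $k\geq1$, every subgroup of $\I(\Sigma,S)$ that contains $\gamma_k\I(\Sigma,S)$ is finitely generated. In particular, $\K(\Sigma,S)$ and all the groups $\J_k(\Sigma,S)$ are finitely generated.
\end{maintheorem}

The case $S=\Sigma$ gives the classical groups. The bound on the genus is sharp: in genus 2 none of these subgroups is finitely generated (Section \ref{low}). Our proofs give no bound on the number of generators, so they do not replace the explicit generating sets of \cite{St} for two boundary components.

\subsection*{Stabilizers of multicurves}
Putman asked whether the stabilizer of a nonseparating curve in the Torelli group is finitely generated \cite[Question 1.1]{P3}, and \cite{St} shows that it is in genus at least 4. Theorem \ref{thmB} gives the following extension.

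\begin{corollary}\label{stab}
Let $M$ be a multicurve in a closed surface $\Sigma$ such that every component of $\Sigma\setminus M$ has genus at least 3. Then the stabilizer of $M$ in $\J_k(\Sigma)$ is finitely generated for every $k\geq1$.
\end{corollary}

\subsection*{Lower central series}
The stable range disappears for a reason that has nothing to do with surfaces.

\begin{maintheorem}\label{thmC}
Let $G$ be any group and let $k\geq2$. If $\gamma_kG$ is finitely generated, then so is $\gamma_{k+1}G$.
\end{maintheorem}

For example, let $\mathrm{IA}_n$ be the Torelli subgroup of the automorphism group of a free group of rank $n$. Its commutator subgroup is finitely generated for $n\geq 4$ \cite{EH}. Hence so is $\gamma_k\mathrm{IA}_n$ for all $k\geq 2$ and $n\geq4$; for $k\geq 3$ the range in \cite{CEP} was $n\geq4k-3$.

Like \cite{EH,CEP}, we use the Bieri--Neumann--Strebel (BNS) invariant. We work with a version of Brown's description of it by actions on trees \cite{Br}, and we take from \cite{CEP} the use of Zariski density to put a character in general position. There are two new ingredients. The first is a distortion argument, which proves Theorem \ref{thmC}. The second is an argument with three loops in a disc with three holes (Lemma \ref{triple}). It takes the place of the connectivity of the commuting graph of bounding pair maps, which is used in \cite{CEP,St} and fails for the Torelli group in genus 3. A different approach to kernels of maps onto nilpotent groups is due to Klinge \cite{Kl}.

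\subsection*{Notation}
Surfaces are compact, connected and oriented, and homology has integer coefficients unless we say otherwise. The letter $\Sigma$ always denotes a surface with at most one boundary component, and subsurfaces lie in its interior. We write $T_c$ for the Dehn twist about $c$ and $\iota$ for the algebraic intersection number. We put $[f,h]=fhf^{-1}h^{-1}$, $\gamma_1G=G$ and $\gamma_{k+1}G=[G,\gamma_kG]$. A \emph{character} of a group is a homomorphism to $(\Rr,+)$.

\subsection*{Outline of the paper}
Section 2 collects the facts that we need about Torelli groups. Section 3 develops a fixed point criterion for the BNS invariant and proves Theorem \ref{thmC}. Section 4 applies the criterion to the largest Torelli group of a surface. Section 5 deduces Theorems \ref{thmA} and \ref{thmB} and Corollary \ref{stab}.

\section{Torelli groups and the symplectic representation}

In this section we introduce a group $\U(S)$ that contains all the Torelli groups of $S$, and we state the results of Johnson and Putman that we use. Standard facts about mapping class groups can be found in \cite{FM}.

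\subsection{Basics on mapping class groups}\label{basics}

Let $\partial$ be a boundary component of a surface $S$. Let $S'$ be obtained by capping $\partial$ with a disc with centre $*$. The map $\Mod(S)\to\Mod(S')$ is onto, and its kernel $\Pi$ is the \emph{disc-pushing subgroup}. It is a quotient of the fundamental group of the unit tangent bundle of $S'$, so it is finitely generated. It contains the central element $T_\partial$. It also contains $T_cT_{c'}^{-1}$ whenever $c,c',\partial$ bound a pair of pants.

Suppose that $S$ has genus at least 2. Then $\Mod(S)/\langle T_\partial\rangle=\Mod(S',*)$, and the normal subgroup $\Pi/\langle T_\partial\rangle$ can be identified with $\pi_1(S',*)$ in such a way that
\begin{equation}\label{push}
f\alpha f^{-1}=f_*(\alpha)\qquad\text{for } f\in\Mod(S',*),\ \alpha\in\pi_1(S',*).
\end{equation}
See \cite[Section 4.2]{FM}.

\subsection{The largest Torelli group}

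Let $\overline S$ be the closed surface obtained by capping all the boundary components of $S$. We define $\U(S)$ to be the kernel of the action of $\Mod(S)$ on $\HH_1(\overline S)$. If $S$ has at most one boundary component, then $\U(S)=\I(S)$. With the notation above, there is an exact sequence
\begin{equation}\label{birman}
1\to\Pi\to\U(S)\to\U(S')\to1.
\end{equation}

\begin{lemma}\label{flag}
Let $S\subset\Sigma$ and $H=\HH_1(\Sigma)$. Let $D\subset V\subset H$ be the images of $\HH_1(\partial S)$ and $\HH_1(S)$. Then $V/D\cong\HH_1(\overline S)$ equivariantly, the group $\U(S)$ acts trivially on $D$, $V/D$ and $H/V$, and
\[ \gamma_3\U(S)\leq\I(\Sigma,S)\leq\U(S). \]
\end{lemma}

\begin{proof}
The natural map $\HH_1(\overline S)=\HH_1(S)/\HH_1(\partial S)\to V/D$ is onto. It preserves $\iota$, which is nondegenerate on $\HH_1(\overline S)$, so it is an isomorphism. This gives $\I(\Sigma,S)\leq\U(S)$. Every $f\in\Mod(S)$ fixes $D$ pointwise. Since $f$ is the identity outside $S$, it also satisfies $(f-1)H\subset V$. Thus $\U(S)$ acts trivially on the three quotients of the flag $0\subset D\subset V\subset H$. Its image in $\mathrm{Aut}(H)$ is therefore nilpotent of class at most 2.
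\end{proof}

\subsection{Generators and abelianization}

A \emph{genus 1 bounding pair map} is an element $T_cT_{c'}^{-1}$, where $c,c'$ are disjoint nonseparating curves that bound a torus with two holes. Let $H=\HH_1(\Sigma)$. The Johnson homomorphism $\tau$ maps $\I(\Sigma)$ to $\bigwedge^3H$ if $\Sigma$ has boundary, and to $(\bigwedge^3H)/H$ if $\Sigma$ is closed. It is $\Mod(\Sigma)$-equivariant, and its kernel is $\K(\Sigma)$.

\begin{theorem}[Johnson \cite{J1,J2,J3}]\label{johnson}
Let $\Sigma$ be closed of genus at least 3. Then $\I(\Sigma)$ is generated by finitely many genus 1 bounding pair maps, and every character of $\I(\Sigma)$ factors through $\tau$.
\end{theorem}

\begin{theorem}[Putman {\cite[Theorem B]{P4}}]\label{putman}
Let $S\subset\Sigma$ have genus at least 3, and let $G$ be the image of $\I(\Sigma,S)$ in $\I(\Sigma)$. Then $\HH_1(G;\Qq)\cong\tau(G)\otimes\Qq$.
\end{theorem}

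The next lemma is the general position argument of \cite[Section 3]{CEP}.

\begin{lemma}\label{zariski}
Let $W$ be a finite-dimensional polynomial representation of $\Sp_{2g}(\Rr)$, let $\ell\in W^*$, and let $w_1,\dots,w_m\in W$. Suppose that for each $i$ there is $\phi_i\in\Sp_{2g}(\Zz)$ with $\ell(\phi_iw_i)\neq0$. Then there is a single $\phi\in\Sp_{2g}(\Zz)$ with $\ell(\phi w_i)\neq0$ for all $i$.
\end{lemma}

\begin{proof}
The functions $\phi\mapsto\ell(\phi w_i)$ are nonzero regular functions on the irreducible variety $\Sp_{2g}$. So their product is nonzero, and it cannot vanish on the Zariski dense subset $\Sp_{2g}(\Zz)$.
\end{proof}

\section{Characters and ultrametric spaces}

The goal of this section is to turn finite generation into a fixed point problem. Theorem \ref{thmC} then follows quickly.

\subsection{The BNS invariant}

Let $G$ be a group with a finite symmetric generating set $Z$. Its Cayley graph has edges $\{u,uz\}$ for $u\in G$ and $z\in Z$. We denote by $\BNS(G)$ the set of nonzero characters $\chi$ for which $\{u\in G\mid\chi(u)\geq0\}$ spans a connected subgraph. This set does not depend on $Z$.

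\begin{theorem}[Bieri--Neumann--Strebel \cite{BNS}; see {\cite[Theorem A4.1]{Str}}]\label{bns}
Let $G$ be finitely generated and let $[G,G]\leq N\leq G$. Then $N$ is finitely generated if and only if every nonzero character of $G$ that vanishes on $N$ lies in $\BNS(G)$.
\end{theorem}

\begin{definition}
Let $\chi$ be a character of a group $G$, which need not be finitely generated. A \emph{$\chi$-space} for $G$ is a nonempty complete ultrametric space $(X,d)$ with an action of $G$ such that
\[ d(fx,fy)=e^{-\chi(f)}d(x,y)\qquad\text{for all } f\in G,\ x,y\in X. \]
An element $f\in G$ is \emph{live} if $\chi(f)\neq0$.
\end{definition}

Let $G$ be finitely generated and let $\chi\neq0$. We construct a $\chi$-space $X_\chi(G)$; it plays the role of the space of ends of a tree in \cite{Br}. Put $d(u,u)=0$, and for distinct $u,v\in G$ put
\[ d(u,v)=\inf_\omega\ \max_{w\in\omega}\ e^{-\chi(w)}. \]
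Here $\omega$ runs over the paths from $u$ to $v$ in the Cayley graph, and $w$ runs over the vertices of $\omega$. Concatenating paths shows that $d$ is an ultrametric. For $u\neq v$ and any $f\in G$ we have
\begin{equation}\label{dprop}
d(u,v)\geq e^{-\chi(u)},\qquad d(fu,fv)=e^{-\chi(f)}d(u,v).
\end{equation}
Let $\widehat G$ be the completion of $(G,d)$ and set $X_\chi(G)=\widehat G\setminus G$.

By \eqref{dprop}, the points of $G$ are isolated in $\widehat G$. So $X_\chi(G)$ is closed, and it is invariant under the left action of $G$. It is nonempty, since the positive powers of an element $z$ with $\chi(z)>0$ form a Cauchy sequence with distinct terms. Hence it is a $\chi$-space. Note also that if $u_i\in G$ converge to a point of $X_\chi(G)$, then $\chi(u_i)\to+\infty$, again by \eqref{dprop}.

\begin{lemma}\label{criterion}
If $G$ fixes a point of $X_\chi(G)$, then $\chi\in\BNS(G)$.
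\end{lemma}

\begin{proof}
Let $x$ be a fixed point. If $\chi(u)\geq0$, then $d(u,x)=e^{-\chi(u)}d(1,x)\leq d(1,x)$, and so $d(1,u)\leq d(1,x)$. Hence there is a constant $c\geq 0$ such that every $u$ with $\chi(u)\geq0$ is joined to $1$ by a path on which $\chi\geq-c$.

Choose $z\in Z$ with $\chi(z)>0$, and choose $m\geq 1$ with $m\chi(z)\geq c$. Given $u$ with $\chi(u)\geq0$, take such a path from $1$ to $z^{-m}uz^m$ and translate it by $z^m$. The result joins $z^m$ to $uz^m$, and $\chi\geq0$ on it. Adding the paths $1,z,\dots,z^m$ and $u,uz,\dots,uz^m$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

Put $N=\gamma_kG$. Since $[N,N]\leq\gamma_{k+1}G$, by Theorem \ref{bns} it is enough to show that every nonzero character $\chi$ of $N$ that vanishes on $\gamma_{k+1}G$ lies in $\BNS(N)$. Fix a finite symmetric generating set $Z$ of $N$ and put $X=X_\chi(N)$. We will show that $X$ is a single point, so that Lemma \ref{criterion} applies.

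For $f\in G$ let $c_f$ be the automorphism $u\mapsto fuf^{-1}$ of $N$. It preserves $\chi$. Put $L_f=\max_{z\in Z}d(1,c_f(z))$. For each edge $\{u,uz\}$, equation \eqref{dprop} gives
\[ d\big(c_f(u),c_f(uz)\big)=e^{-\chi(u)}d(1,c_f(z))\leq L_f\,e^{-\chi(u)}. \]
Applying the ultrametric inequality along paths, we see that $c_f$ is $L_f$-Lipschitz on $(N,d)$. Therefore conjugation extends to an action of $G$ on $X$ by bi-Lipschitz maps.

For $w\in N$, the map $c_w$ agrees on $X$ with the left action of $w$. Indeed, if $u_i\in N$ converge to a point of $X$, then
\[ d(wu_iw^{-1},wu_i)=e^{-\chi(wu_i)}d(w^{-1},1)\longrightarrow0. \]
So $c_w$ multiplies all distances in $X$ by exactly $e^{-\chi(w)}$.

Since $k\geq2$, the group $N$ is generated by the commutators $[f,h]$ with $f\in G$ and $h\in\gamma_{k-1}G$. These are central modulo $\gamma_{k+1}G$, so $\chi([f^i,h^j])=ij\,\chi([f,h])$ for all $i,j\in\Zz$. We may thus choose $f$ and $h$ with $\chi([f,h])=-\varepsilon<0$. Let $L$ be a common Lipschitz constant for $c_f^{\pm1}$ and $c_h^{\pm1}$. The element $[f^m,h^m]\in N$ acts on $X$ as an $L^{4m}$-Lipschitz map, and it multiplies distances by $e^{\varepsilon m^2}$. For large $m$ this is possible only if $X$ is a single point. \qed

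\subsection{Fixed points of live elements}

Let $X$ be a $\chi$-space for a group $G$. If $f$ is live, then $f$ or $f^{-1}$ is a contraction, so $f$ has a unique fixed point $p(f)$. We have $p(f^{-1})=p(f)$ and $p(hfh^{-1})=h\,p(f)$. In particular, every element that commutes with $f$ fixes $p(f)$. This is the familiar commutation argument for BNS invariants; see \cite{KMM,EH}. Moreover,
\begin{equation}\label{disp}
d(x,p(f))\leq d(x,fx)\qquad\text{for all }x\in X.
\end{equation}
Indeed, if $x\neq p(f)$, then $d(x,p(f))\neq d(fx,p(f))$, and in an ultrametric space $d(x,fx)$ must equal the larger of the two.

\begin{lemma}\label{equal}
Let $A_1,A_2,B\in G$ be live, and suppose that $C=A_1A_2$ satisfies $\chi(C)=0$. Suppose that there is $t\in G$ with
\[ tA_1t^{-1}=CA_1C^{-1},\qquad tA_2t^{-1}=CA_2C^{-1},\qquad tBt^{-1}=B. \]
Then $d(p(A_1),p(B))=d(p(A_2),p(B))$.
\end{lemma}

\begin{proof}
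Put $x_i=p(A_i)$ and $y=p(B)$. If $t$ is live, then $C^{-1}t$ is live and commutes with $A_1$ and $A_2$. In that case $x_1=x_2$ and we are done.

Otherwise $t$ is an isometry, with $ty=y$ and $tx_i=Cx_i$. Then $d(Cx_i,y)=d(x_i,y)$, and hence
\[ d(x_i,Cx_i)\leq d(x_i,y)\qquad\text{for } i=1,2. \]
On the other hand $Cx_2=A_1x_2$ and $C^{-1}x_1=A_2^{-1}x_1$. As $C$ is an isometry, \eqref{disp} gives
\[ d(x_2,Cx_2)=d(x_2,A_1x_2)\geq d(x_1,x_2),\qquad d(x_1,Cx_1)=d(x_1,A_2^{-1}x_1)\geq d(x_1,x_2). \]
So $d(x_1,x_2)$ is at most each of $d(x_1,y)$ and $d(x_2,y)$. By the ultrametric inequality these two numbers are equal.
\end{proof}

\section{Pushing maps and the commutator subgroup}

This section is devoted to the following theorem, from which the results in genus at least 3 are derived.

\begin{theorem}\label{comm}
Let $S$ be a surface of genus at least 3 with any number of boundary components. Then $\U(S)$ and $[\U(S),\U(S)]$ are finitely generated.
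\end{theorem}

The main step concerns the disc-pushing subgroup. It is important that this step also works in genus 2, where $\U(S)$ is not finitely generated.

\begin{proposition}\label{pushing}
Let $S$ have genus $g\geq2$, and let $\Pi$ be the disc-pushing subgroup of a boundary component $\partial$. Let $\chi$ be a character of $\U(S)$ that does not vanish on $\Pi$. Then $\U(S)$ has a unique fixed point in every $\chi$-space.
\end{proposition}

\subsection{Triples of loops}\label{triples}

Let $S$ have genus $g\geq 2$, and let $S'$ and $*$ be as in Section \ref{basics}. Put $\pi=\pi_1(S',*)$ and $\Gamma=\U(S)/\langle T_\partial\rangle$. Then $\Gamma$ is the kernel of the action of $\Mod(S',*)$ on $\HH_1(\overline S)$, and $\pi$ is a normal subgroup of $\Gamma$. In this subsection $\chi$ is a character of $\Gamma$ and $X$ is a $\chi$-space for $\Gamma$.

\begin{lemma}\label{factor}
The restriction of $\chi$ to $\pi$ factors through $\HH_1(\overline S)$.
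\end{lemma}

\begin{proof}
The restriction factors through $\HH_1(S')$, so we must show that it kills the class of each boundary component $z$ of $S'$. Choose curves $c,c'$ in $S'\setminus\{*\}$ that are nonseparating in $\overline S$ and bound a pair of pants together with $z$. Then $f=T_cT_{c'}^{-1}$ lies in $\Gamma$. If $\alpha\in\pi$ has $\iota(\alpha,c)=1$, then $f_*[\alpha]=[\alpha]\pm[z]$ in $\HH_1(S')$. By \eqref{push} we have $\chi(f_*\alpha)=\chi(\alpha)$, so $\chi$ kills $[z]$.
\end{proof}

\begin{definition}
A triple $(A_1,A_2,A_3)$ of elements of $\pi$ is \emph{standard} if it is represented by simple loops that meet only at $*$, in such a way that a small circle around $*$ crosses, in order, the beginning of $A_1$, the end of $A_1$, the beginning of $A_2$, the end of $A_2$, the beginning of $A_3$ and the end of $A_3$.
\end{definition}

A regular neighborhood $Y$ of a standard triple is a disc with three holes. The loop $A_i$ goes around the $i$-th hole, and $A_1A_2A_3$ is freely homotopic to the outer boundary. The half twist of $Y$ that exchanges holes $i$ and $i+1$ fixes $*$. It acts by Artin's formula
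\begin{equation}\label{artin}
(A_i,A_{i+1})\longmapsto(A_iA_{i+1}A_i^{-1},A_i)
\end{equation}
and fixes the remaining loop. Thus both the moves \eqref{artin} and cyclic permutations take standard triples to standard triples.

\begin{lemma}\label{triple}
Let $(A_1,A_2,B)$ be a standard triple of live elements such that $[A_1]+[A_2]=0$ in $\HH_1(\overline S)$. Then $p(A_1)=p(A_2)=p(B)$.
\end{lemma}

\begin{proof}
Put $C=A_1A_2$. Then $\chi(C)=0$ by Lemma \ref{factor}. Let $t$ be the Dehn twist, about a curve enclosing the first two holes, that acts as the square of the first half twist. This curve is freely homotopic to $C$, so it is null-homologous in $\overline S$ and $t\in\Gamma$. By \eqref{artin}, the map $t_*$ conjugates $A_1$ and $A_2$ by $C$ and fixes $B$. By \eqref{push}, Lemma \ref{equal} applies and gives
\begin{equation}\label{first}
d(p(A_1),p(B))=d(p(A_2),p(B)).
\end{equation}

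Now permute the triple cyclically to $(A_2,B,A_1)$ and apply \eqref{artin} to the last two entries. We obtain the standard triple $(A_2,BA_1B^{-1},B)$, which also satisfies the hypotheses of the lemma. For this triple, equation \eqref{first} reads
\[ d(p(A_2),p(B))=d(B\,p(A_1),p(B))=e^{-\chi(B)}d(p(A_1),p(B)). \]
Since $\chi(B)\neq0$, comparison with \eqref{first} shows that both distances in \eqref{first} vanish.
\end{proof}

\subsection{Proof of Proposition \ref{pushing}}

Uniqueness holds because $\U(S)$ contains a live element. If the central element $T_\partial$ is live, then $\U(S)$ fixes $p(T_\partial)$. So assume that $\chi(T_\partial)=0$. The fixed set of $T_\partial$ in the given $\chi$-space is closed and invariant. It is nonempty, since it contains $p(f)$ for each live $f$. It is therefore a $\chi$-space for $\Gamma$, and we are in the setting of Section \ref{triples} with $\chi|_\pi\neq0$. It suffices to find a point fixed by $\pi$. Such a point is unique, so it is fixed by $\Gamma$, because $\pi$ is normal.

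Cut $S'$ along a curve through $*$ into a one-holed torus $R$ and a surface $R'$. Choose the usual generators $a_1,b_1,\dots,a_g,b_g,z_1,\dots,z_m$ of $\pi$. They are simple loops meeting only at $*$, and the $z_j$ go around the boundary components of $S'$. We choose them so that $a_1,b_1$ lie in $R$ with $[a_1,b_1]=\partial R$, and all the others lie in $R'$. For each $j$, the loops $a_2$ and $z_j$ span a pair of pants in $R'$. Hence one of the products $a_2^{\pm1}z_j^{\pm1}$ is a simple loop in $R'$, and we call it $z_j'$. The elements $a_i,b_i,z_j'$ generate $\pi$.

By Lemma \ref{factor}, $\chi|_\pi$ is a nonzero functional on $\HH_1(\overline S)$. The group $\Sp_{2g}(\Zz)$ is transitive on primitive vectors, and each of its elements is induced by a homeomorphism of $(S',*)$. By Lemma \ref{zariski}, after applying such a homeomorphism to the whole configuration we may assume that all $a_i$ and $b_i$ are live. Then all $z_j'$ are live too.

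Let $B$ be one of $a_2,b_2,\dots,a_g,b_g,z_1',\dots,z_m'$. Cutting $R$ along a curve parallel to $a_1$ gives a pair of pants. In it, $a_1$ and $b_1a_1^{-1}b_1^{-1}$ go around the two new boundary components, and their product is $\partial R$. Since $B$ is a simple loop in $R'$, the triple
\[ (a_1,\ b_1a_1^{-1}b_1^{-1},\ B^{\pm1}) \]
is standard for one choice of sign. Cutting along a curve parallel to $b_1$ instead shows the same for
\[ (a_1b_1a_1^{-1},\ b_1^{-1},\ B^{\pm1}). \]
Lemma \ref{triple} gives $p(a_1)=p(B)=p(b_1)$. As $g\geq2$, there is at least one such $B$. So all the generators of $\pi$ fix the same point. \qed

\subsection{Closed surfaces}

Let $\Sigma$ be closed of genus $g\geq3$. Let $\mathcal{G}$ be the graph whose vertices are the isotopy classes of curves that bound a one-holed torus. Two vertices are adjacent if their tori can be made disjoint. The following fact is well known; we prove it by the method of \cite{P2}.

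\begin{lemma}\label{graph}
The graph $\mathcal G$ is connected.
\end{lemma}

\begin{proof}
Recall Humphries' generators of $\Mod(\Sigma)$. They are the twists about a chain of curves $c_1,\dots,c_{2g}$ and about a curve $b$ that meets only $c_4$. Let $\delta$ and $\delta'$ bound regular neighborhoods of $c_1\cup c_2$ and $c_5\cup c_6$. Every generator other than $T_{c_3}$ fixes $\delta$. The twist $T_{c_3}$ fixes $\delta'$, so $\delta$ and $T_{c_3}^{\pm1}(\delta)$ are all adjacent to $\delta'$. Hence $\Mod(\Sigma)$ preserves the component of $\delta$. It is transitive on vertices, so this component is all of $\mathcal G$.
\end{proof}

For a vertex $\delta$, let $W_\delta$ be the subsurface of genus $g-1\geq 2$ that it bounds. We regard $\I(W_\delta)=\U(W_\delta)$ as a subgroup of $\I(\Sigma)$. We say that a genus 1 bounding pair map $T_cT_{c'}^{-1}$ \emph{surrounds} $\delta$ if $c,c',\delta$ bound a pair of pants. Such a map lies in the disc-pushing subgroup of $W_\delta$.

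Every genus 1 bounding pair map surrounds some vertex, and every vertex is surrounded by some such map. Moreover, if $\delta$ and $\delta'$ are adjacent, then some element of $\I(W_{\delta'})$ surrounds $\delta$. To construct it, take a nonseparating curve $c$ in $W_\delta\cap W_{\delta'}$, which has genus $g-2\geq1$. Then let $c'$ be a band sum of $c$ and $\delta$ in this subsurface.

\begin{proposition}\label{closed}
Every nonzero character $\chi$ of $\I(\Sigma)$ lies in $\BNS(\I(\Sigma))$.
\end{proposition}

For $g\geq4$ this is proved in \cite{CEP}. The argument below covers all $g\geq3$.

\begin{proof}
By Theorem \ref{johnson}, there are genus 1 bounding pair maps $f_1,\dots,f_m$ that generate $\I(\Sigma)$. Choose a vertex $\delta_i$ surrounded by $f_i$. By Lemma \ref{graph}, there is a finite connected subgraph $\mathcal G_0$ that contains all the $\delta_i$. Enlarge $\{f_1,\dots,f_m\}$ to a finite set $F$ of genus 1 bounding pair maps with the following properties.
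\begin{enumerate}[label=(\roman*)]
\item Each vertex of $\mathcal G_0$ is surrounded by an element of $F$.
\item For each edge $\{\delta,\delta'\}$ of $\mathcal G_0$, some element of $F$ lies in $\I(W_\delta)\cap\I(W_{\delta'})$.
\end{enumerate}

By Theorem \ref{johnson} we can write $\chi=\ell\circ\tau$ with $\ell$ linear. Then $\chi(\phi f\phi^{-1})=\ell(\phi_*\tau(f))$ for $\phi\in\Mod(\Sigma)$ and $f\in F$. All genus 1 bounding pair maps are conjugate in $\Mod(\Sigma)$, and they generate $\I(\Sigma)$. So each $f\in F$ has a live conjugate. By Lemma \ref{zariski}, there is $\phi\in\Mod(\Sigma)$ such that $\phi f\phi^{-1}$ is live for all $f\in F$. After applying $\phi$ to all our choices, we may assume that every element of $F$ is live.

Let $X=X_\chi(\I(\Sigma))$. For each vertex $\delta$ of $\mathcal G_0$, property (i) and Proposition \ref{pushing} show that $\I(W_\delta)$ fixes a point $p_\delta\in X$. If $\{\delta,\delta'\}$ is an edge, then by (ii) a live element fixes both $p_\delta$ and $p_{\delta'}$, so $p_\delta=p_{\delta'}$. Hence all the points $p_\delta$ coincide. This point is fixed by each $f_i\in\I(W_{\delta_i})$, and so by $\I(\Sigma)$. Now apply Lemma \ref{criterion}.
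\end{proof}

\subsection{Proof of Theorem \ref{comm}}

We show by induction on the number of boundary components that $\U(S)$ is finitely generated and that all its nonzero characters lie in $\BNS(\U(S))$. Theorem \ref{bns} then finishes the proof. The closed case is Theorem \ref{johnson} together with Proposition \ref{closed}.

For the inductive step consider the sequence \eqref{birman}. The groups $\Pi$ and $\U(S')$ are finitely generated, so $\U(S)$ is too. Let $\chi$ be a nonzero character of $\U(S)$. If $\chi|_\Pi\neq0$, then $\chi\in\BNS(\U(S))$ by Proposition \ref{pushing} and Lemma \ref{criterion}.

If $\chi|_\Pi=0$, then $\chi$ descends to a character of $\U(S')$, which lies in $\BNS(\U(S'))$ by induction. Take a finite symmetric generating set of $\U(S)$ that contains generators of $\Pi$, and use its image for $\U(S')$. Paths on which $\chi\geq0$ lift from $\U(S')$ to $\U(S)$, and each coset of $\Pi$ spans a connected subgraph on which $\chi$ is constant. Hence $\chi\in\BNS(\U(S))$. \qed

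\section{Proofs of Theorems \ref{thmA} and \ref{thmB}}

We now pass from $\U(S)$ to the Torelli groups of $S$. We use repeatedly that if $N$ is a finitely generated normal subgroup of $G$ and $G/N$ is polycyclic, then every subgroup between $N$ and $G$ is finitely generated. Recall that finitely generated nilpotent groups are polycyclic.

\subsection{Genus at least 3}

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $\U=\U(S)$ and $G=\I(\Sigma,S)$. By Theorems \ref{comm} and \ref{thmC}, all the groups $\gamma_m\U$ are finitely generated. Hence so is every subgroup of $\U$ that contains one of them. By Lemma \ref{flag}, this applies to $G$.

Next we show that $[G,G]$ is finitely generated. Adding a handle to a component of $\Sigma\setminus S$ adds to $\HH_1(\Sigma)$ a summand on which $\Mod(S)$ acts trivially, so it does not change $G$. We may therefore assume that each component of $\Sigma\setminus S$ has positive genus. Then $\lambda_*$ is injective \cite[Theorem 3.18]{FM}, and we regard $G$ as a subgroup of $\I(\Sigma)$. Let $K$ be the kernel of $\tau|_G$. For $u\in\U$ and $f\in G$ we have $[u,f]\in G$ and
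\[ \tau([u,f])=(u-1)\tau(f). \]
By Lemma \ref{flag}, $H=\HH_1(\Sigma)$ has a finite filtration with trivial $\U$-action on the successive quotients. The same is then true of $H^{\otimes3}$, and of the target of $\tau$, which is a quotient of $H^{\otimes 3}$. Since $\gamma_3\U\leq G$, it follows that $\gamma_m\U\leq K$ for some $m$. So $K$ is finitely generated. By Theorem \ref{putman}, the finitely generated abelian groups $G/[G,G]$ and $G/K$ have the same rank. Hence $[G,G]$ has finite index in $K$, and it is finitely generated.

By Theorem \ref{thmC}, every $\gamma_kG$ is finitely generated. As $G/\gamma_kG$ is polycyclic, so is every subgroup between $\gamma_kG$ and $G$. Finally, for the original embedding, $\gamma_k\I(\Sigma)\leq\J_k(\Sigma)$ implies $\gamma_kG\leq\J_k(\Sigma,S)\leq G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stab}]
Let $S_1,\dots,S_m$ be the components of the complement of an open regular neighborhood of $M$. The image of the natural map $\mu:\prod_i\Mod(S_i)\to\Mod(\Sigma)$ has finite index in the stabilizer of $M$. So it suffices to show that $E=\mu^{-1}(\J_k(\Sigma))$ is finitely generated.

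By Lemma \ref{flag}, $\HH_1(\overline{S_i})$ is a subquotient of $\HH_1(\Sigma)$, and $\mu(f_1,\dots,f_m)$ acts on it as $f_i$ does. Therefore
\[ \prod_i\gamma_k\I(\Sigma,S_i)\ \leq\ E\ \leq\ \prod_i\U(S_i). \]
The group on the left is finitely generated by Theorem \ref{thmB}, and it is normal in the group on the right. The quotient is polycyclic, because each $\U(S_i)/\I(\Sigma,S_i)$ and each $\I(\Sigma,S_i)/\gamma_k\I(\Sigma,S_i)$ is finitely generated and nilpotent.
\end{proof}

\subsection{Genus at most 2}\label{low}

Theorem \ref{thmB} contains the case $g\geq3$ of Theorem \ref{thmA}. It remains to treat $g\leq2$. Put $G=\I(\Sigma,S)$. Capping the boundary of $\Sigma$ does not change $G$, so we assume that $\Sigma$ is closed. A component of $\partial S$ is nonseparating in $\Sigma$ exactly when the adjacent component of $\Sigma\setminus S$ is also adjacent to another component of $\partial S$.

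\subsubsection*{Genus 2}
Choose a subsurface $S_0\subset S$ of genus 2 with one boundary component. Then $\I(S_0)$ maps into $G$ and onto $\I(\overline S)$. So the map $G\to\I(\overline S)$ is onto. The group $\I(\overline S)$ is not finitely generated \cite{MM}; in fact it is free of infinite rank \cite{Me}. A finitely generated subgroup of it lies in a free factor of finite rank, so it cannot contain $\gamma_k\I(\overline S)$. Hence no subgroup between $\gamma_kG$ and $G$ is finitely generated.

\subsubsection*{The finitely generated cases}
Consider the components $Q$ of $\Sigma\setminus S$ that are adjacent to only one component of $\partial S$. Replace each of them by a disc to get a surface $\Sigma^\circ$, and add these discs to $S$ to get $S^\circ\subset\Sigma^\circ$. Then $S^\circ$ has $r$ boundary components, and
\[ \HH_1(\Sigma)\cong\HH_1(\Sigma^\circ)\oplus\bigoplus_Q\HH_1(Q). \]
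The group $\Mod(S)$ acts trivially on each $\HH_1(Q)$, and it acts on $\HH_1(\Sigma^\circ)$ through $\Mod(S^\circ)$. So $G$ is the full preimage of $\I(\Sigma^\circ,S^\circ)$ under the surjection $\Mod(S)\to\Mod(S^\circ)$. The kernel of this surjection is an iterated extension of disc-pushing subgroups, so it is finitely generated.

If $g=1$ and $r=0$, then $S^\circ$ is a torus and $\I(\Sigma^\circ,S^\circ)$ is trivial. If $g=0$ and $r\leq3$, then $\Mod(S^\circ)$ is a finitely generated abelian group. In both cases $G$ is finitely generated.

\subsubsection*{The remaining cases}
In each remaining case we construct a surjection $q$ from $\U(S)$ to a free group $F$ of rank 2 such that $q(G)$ has infinite index. The subgroup $q(G)$ is normal, and it contains $\gamma_3F\neq1$ by Lemma \ref{flag}. A nontrivial normal subgroup of infinite index in a free group is not finitely generated. So $G$ is not finitely generated either.

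Suppose that $g=1$ and $r>0$. Choose boundary components $\partial_1,\partial_2$ adjacent to the same component of $\Sigma\setminus S$. Let $*_1,*_2\in\overline S$ be the centres of the discs that cap them. Since $\Mod(\overline S,*_1)=\mathrm{SL}_2(\Zz)$, the group $\U(S)$ maps onto the point-pushing subgroup $F=\pi_1(\overline S\setminus\{*_1\},*_2)$ of $\Mod(\overline S,*_1,*_2)$. Call this map $q$.

Choose a closed curve in $\Sigma$ that meets $S$ in a single arc $\alpha$ from $\partial_1$ to $\partial_2$. For $f\in G$ the cycle $f(\alpha)-\alpha$ vanishes in $\HH_1(\Sigma)$. By Lemma \ref{flag} it also vanishes in $\HH_1(\overline S)=F/[F,F]$. Up to sign, its class there is the class of $q(f)$. Hence $q(G)\leq[F,F]$.

Finally, suppose that $g=0$ and $r\geq4$, so that $\U(S)=\Mod(S)$. There are distinct boundary components $\partial_1,\dots,\partial_4$ and oriented closed curves $z,z'$ in $\Sigma$ such that $z\cap S$ is an arc from $\partial_1$ to $\partial_2$ and $z'\cap S$ is an arc from $\partial_3$ to $\partial_4$. Define
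\[ \psi(f)=\iota\big(f_*[z]-[z],[z']\big)\qquad\text{for } f\in\Mod(S). \]
In the notation of Lemma \ref{flag} we have $V=D$. So $\psi$ is a homomorphism, and it vanishes on $G$. Up to a global sign, $\psi(T_c)=\iota(c,z)\,\iota(c,z')$. Up to a global sign again, this equals $1$ if $c$ partitions the four boundary components as $13|24$, equals $-1$ if it partitions them as $14|23$, and equals $0$ otherwise.

Let $q$ be the surjection onto the pure mapping class group $F$ of the sphere $\overline S$, marked at the centres of the discs capping $\partial_1,\dots,\partial_4$. The group $F$ is generated by three Dehn twists, one for each of the partitions $12|34$, $13|24$, $14|23$, with the single relation that their product is trivial. Every nontrivial Dehn twist in $F$ is conjugate to the generator with the same partition. The values $0,1,-1$ define a nonzero homomorphism $\overline\psi:F\to\Zz$. Since Dehn twists generate $\Mod(S)$, we get $\psi=\pm\overline\psi\circ q$. Hence $q(G)\leq\ker\overline\psi$ has infinite index. This completes the proof of Theorem \ref{thmA}. \qed

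\begin{thebibliography}{99}

\bibitem{BNS} R. Bieri, W. D. Neumann and R. Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987), 451--477.

\bibitem{Br} K. S. Brown, \emph{Trees, valuations, and the Bieri--Neumann--Strebel invariant}, Invent. Math. 90 (1987), 479--504.

\bibitem{CEP} T. Church, M. Ershov and A. Putman, \emph{On finite generation of the Johnson filtrations}, J. Eur. Math. Soc. 24 (2022), 2875--2914.

\bibitem{EH} M. Ershov and S. He, \emph{On finiteness properties of the Johnson filtrations}, Duke Math. J. 167 (2018), 1713--1759.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{Ga} A. A. Gaifullin, \emph{Finite generation of abelianizations of the genus 3 Johnson kernel and the commutator subgroup of the Torelli group for $\mathrm{Out}(F_3)$}, arXiv:2507.20710.

\bibitem{J1} D. Johnson, \emph{Homeomorphisms of a surface which act trivially on homology}, Proc. Amer. Math. Soc. 75 (1979), 119--125.

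\bibitem{J2} D. Johnson, \emph{The structure of the Torelli group I: A finite set of generators for $\mathcal I$}, Ann. of Math. 118 (1983), 423--442.

\bibitem{J3} D. Johnson, \emph{The structure of the Torelli group III: The abelianization of $\mathcal I$}, Topology 24 (1985), 127--144.

\bibitem{Kl} K. Klinge, \emph{Sigma invariants for partial orders on nilpotent groups}, arXiv:2311.00620.

\bibitem{KMM} N. Koban, J. McCammond and J. Meier, \emph{The BNS-invariant for the pure braid groups}, Groups Geom. Dyn. 9 (2015), 665--682.

\bibitem{MM} D. McCullough and A. Miller, \emph{The genus 2 Torelli group is not finitely generated}, Topology Appl. 22 (1986), 43--49.

\bibitem{Me} G. Mess, \emph{The Torelli groups for genus 2 and 3 surfaces}, Topology 31 (1992), 775--790.

\bibitem{Ps} N. Pshenichnyi, \emph{The commutator subgroup of the Torelli group of a genus-three surface has finitely generated abelianization}, arXiv:2611.24813.

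\bibitem{P1} A. Putman, \emph{Cutting and pasting in the Torelli group}, Geom. Topol. 11 (2007), 829--865.

\bibitem{P2} A. Putman, \emph{A note on the connectivity of certain complexes associated to surfaces}, Enseign. Math. 54 (2008), 287--301.

\bibitem{P3} A. Putman, \emph{Small generating sets for the Torelli group}, Geom. Topol. 16 (2012), 111--125.

\bibitem{P4} A. Putman, \emph{The Johnson homomorphism and its kernel}, J. Reine Angew. Math. 735 (2018), 109--141.

\bibitem{Str} R. Strebel, \emph{Notes on the Sigma invariants}, arXiv:1204.0214.

\bibitem{St} C. Stylianakis, \emph{Finiteness properties of the Torelli group of surfaces with 2 boundary components}, arXiv:2601.05834.

\end{thebibliography}

\end{document}
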